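\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{Hyperbolicity versus non-hyperbolic ergodic measures on surfaces:\\ the $C^1$-density of Axiom A}
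\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that hyperbolic diffeomorphisms are $C^1$-dense on every closed surface, as conjectured by Smale. In dimension two this strengthens the theorem of Cheng, Crovisier, Gan, Wang and Yang on non-hyperbolic homoclinic classes, and it gives the global $C^1$ conjecture of D\'\i az and Gorodetski.
\end{abstract}

\section{Introduction}
\subsection{Backgrounds and main results}

Let $M$ be a closed connected manifold. A diffeomorphism is \emph{hyperbolic} if its chain-recurrent set is hyperbolic, that is, if it satisfies Axiom A and has no cycle. This is an open condition. It is not $C^1$-dense in general~\cite{as}, and on surfaces it is not $C^2$-dense~\cite{n}. D\'\i az and Gorodetski~\cite{dg} proposed that its failure should be detected by a \emph{non-hyperbolic} ergodic measure, one with a zero Lyapunov exponent.

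\begin{conjecture}[D\'\i az, Gorodetski]\label{c.dg}
For $r\geq1$, every diffeomorphism in an open and dense subset of $\diff^r(M)$ is hyperbolic or preserves a non-hyperbolic ergodic measure.
\end{conjecture}

The main general result in this direction is local.

\begin{theorem*}[Cheng, Crovisier, Gan, Wang, Yang~\cite{ccgwy}]
Each non-hyperbolic homoclinic class of a $C^1$-generic diffeomorphism carries a non-hyperbolic ergodic measure.
\end{theorem*}

Under further assumptions the measure may have positive entropy~\cite{bbd} or several zero exponents~\cite{wz}. See~\cite{dyz} for a dichotomy among conservative partially hyperbolic systems.

This theorem does not give Conjecture~\ref{c.dg}, even on surfaces. It holds only generically, and it says nothing about a diffeomorphism whose homoclinic classes are all hyperbolic but which has classes without periodic points. It also leaves open whether its hypothesis can be satisfied on a surface. The discussion in~\cite[Section 1.2]{ccgwy} relates this question to the following older problem.

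\begin{conjecture}[Smale]\label{c.smale}
On a closed surface, hyperbolic diffeomorphisms are $C^1$-dense.
\end{conjecture}

The closest earlier results are the following.
\begin{itemize}
\item[--] Pujals and Sambarino~\cite{ps} proved that every surface diffeomorphism is a $C^1$-limit of hyperbolic ones or of ones with a homoclinic tangency. The possible obstructions to Conjecture~\ref{c.smale} are analysed in~\cite{abcd}.
\item[--] Moreira~\cite{mo} proved that tangencies between the laminations of given horseshoes are never $C^1$-robust. The conjecture was then proved for a toy model of H\'enon dynamics~\cite{mmp}.
\item[--] Crovisier and Pujals~\cite{cp} described the critical set that obstructs domination, and the dynamics of dissipative maps of the disc for which it is not recurrent.
\end{itemize}
The remaining difficulty is the recurrence of the tangencies, which need not belong to any given horseshoe. We prove Conjecture~\ref{c.smale}.

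\begin{maintheorem}
If $M$ is a closed surface, the hyperbolic diffeomorphisms form an open and dense subset of $\diff^1(M)$.
\end{maintheorem}

The spectral decomposition theorem then gives the following improvement of~\cite{ccgwy} in dimension two.

\begin{corollary*}
For every $f$ in an open and dense subset of $\diff^1(M)$, $\dim M=2$:
\begin{itemize}
\item[--] there are finitely many chain-recurrence classes, and each is a hyperbolic homoclinic class;
\item[--] the Lyapunov exponents of all ergodic measures are bounded away from zero.
\end{itemize}
In particular Conjecture~\ref{c.dg} holds for $r=1$ on surfaces, and there is no $C^1$ Newhouse phenomenon on surfaces.
\end{corollary*}

The proof leaves the class of diffeomorphisms and returns to it at the end. It is enough to treat a smooth Kupka--Smale diffeomorphism $f$ with a sink. We approximate it in the Lipschitz distance by a \emph{model} (Definition~\ref{d.model}). This is a piecewise affine homeomorphism with rational data that is uniformly hyperbolic outside some harmless attractors and repellers. As in Lozi's maps, the tangencies have become corners.

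\begin{theoremalph}\label{t.A}
There are models arbitrarily close to $f$.
\end{theoremalph}

The hyperbolic part of a model may contain attractors and repellers with corners. We destroy them by creating finitely many sinks and sources.

\begin{theoremalph}\label{t.B}
There are models without stable or unstable arcs arbitrarily close to $f$.
\end{theoremalph}

The hyperbolic part then has gaps at all scales. We move the corners into the gaps and smooth them.

\begin{theoremalph}\label{t.C}
For small $\eps$, if a model without stable or unstable arcs is at distance less than $\eps$ from $f$, then some hyperbolic diffeomorphism is at distance less than $2\eps$ from $f$.
\end{theoremalph}

These theorems are proved in Sections~\ref{s.A}, \ref{s.B} and~\ref{s.C}. Together they give the Main Theorem.

Several ideas come from earlier work. Theorem~\ref{t.A} is a nonlinear counterpart of the density of domination among discontinuous cocycles, due to Millionshchikov~\cite{mi} and Cong~\cite{cong}. Its proof uses a form of Thurston's jiggling~\cite{th}, the conjugacies of~\cite{bcw}, and markers as in~\cite{sz}. Theorem~\ref{t.B} uses the growth estimates of piecewise hyperbolic dynamics~\cite{y,ch}, Katok's closing argument~\cite{k} and Smale's derived-from-Anosov surgery. In Theorem~\ref{t.C}, the idea of enlarging gaps by spreading a distortion over many iterates is Moreira's~\cite{mo}.

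\subsection{What remains in higher dimension}

We do not prove Conjecture~\ref{c.dg} for $\dim M\geq3$ or for $r\geq2$. Our perturbations have very large second derivatives. Moreover, Theorem~\ref{t.C} uses that the corners lie on curves, which can be cut into short intervals by finitely many points. In higher dimension they lie on hypersurfaces, and a hypersurface can meet a hyperbolic set robustly.

\section{Preliminary}

The letters $C$ and $c$ denote positive constants that depend only on objects already fixed.

\subsection{Hyperbolicity of sequences of matrices}

For $A\in GL(2,\RR)$ put $j(A)=\frac12\log|\det A|$ and $\sigma(A)=\log\|A\|-j(A)\geq0$. Given a sequence $(A_k)$ and $a\leq b$, let $\sigma(a,b)$ and $j(a,b)$ be their values at $A_{b-1}\cdots A_a$. Up to a factor $2$, the numbers $\sigma(a,b)$ are the mutual distances of a sequence of points of the hyperbolic plane. The \emph{defect} of three times $a\leq b\leq b'$ is $\sigma(a,b)+\sigma(b,b')-\sigma(a,b')\geq0$.

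All our sequences are bounded, together with their inverses. A family of sequences is \emph{dominated}, respectively \emph{hyperbolic}, if for uniform constants
\[
\sigma(a,b)\geq c(b-a)-C,\qquad\text{respectively}\qquad \sigma(a,b)\geq|j(a,b)|+c(b-a)-C.
\]
This is equivalent to the existence of a dominated splitting, respectively of a hyperbolic splitting of saddle type~\cite{bg}. In a dominated family the defects are bounded. A sequence is \emph{$T$-dominated} if it has an invariant splitting $E\oplus F$ such that $T$ consecutive matrices always expand $F$ at least twice as much as $E$.

The next lemma is the local-to-global principle for broken geodesics.

\begin{lemma}\label{l.chain}
There is a universal constant $C_0$ with the following property. Let $s_0<\dots<s_n$, and let $\delta_i\geq0$ bound the defect of $s_{i-1},s_i,s_{i+1}$ for $0<i<n$. Put $\delta_0=\delta_n=0$. If $\sigma(s_i,s_{i+1})\geq\delta_i+\delta_{i+1}+C_0$ for all $i$, then
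\[
\sigma(s_0,s_n)\geq\sum_{i<n}\big(\sigma(s_i,s_{i+1})-\delta_i-C_0\big).
\]
\end{lemma}

\begin{proof}
The defect is twice a Gromov product. By induction, the four-point inequality shows that the defect of $s_0,s_i,s_{i+1}$ is at most $\delta_i+C_0$.
\end{proof}

We use repeatedly the following standard consequence, which we call \emph{robustness}. Domination and hyperbolicity can be checked on time intervals of a fixed large length, and hence survive small perturbations of the matrices on these intervals. The same holds for uniform contraction and uniform expansion.

\subsection{Previous results}

\begin{theorem}[\cite{ps}; see also {\cite[Th\'eor\`eme 10.1]{cr}}]\label{t.ps}
Let $M$ be a closed surface.
\begin{enumerate}
\item Every $f\in\diff^1(M)$ is a limit of hyperbolic diffeomorphisms or of diffeomorphisms with a homoclinic tangency.
\item Let $f$ be $C^2$. Let $K\subset\Omega(f)$ be a compact invariant set with a dominated splitting, whose periodic points are hyperbolic saddles. Then $K$ is the union of a hyperbolic set and of finitely many normally hyperbolic periodic circles whose return maps are conjugate to irrational rotations.
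\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme 3.1]{bc}}]\label{t.tower}
Assume that the periodic orbits of $f$ are hyperbolic, and let $m\geq1$. There are an open set $U$, with arbitrarily small components, and a compact set $U'\subset U$ such that $\overline U,\dots,f^m(\overline U)$ are disjoint and every non-periodic orbit meets $U'$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 3.1 and Theorem 4.1]{bb}}]\label{t.bb}
For $L>1$ and $\eps>0$ there are $T$ and $\pi_0$ with the following property. Let $(A_k)$ be a sequence in $GL(2,\RR)$ of period at least $\pi_0$, with $\|A_k^{\pm1}\|\leq L$, which is not $T$-dominated. Then it is the origin of a path of periodic sequences, all $\eps$-close to it, along which the sum of the two Lyapunov exponents is constant and the larger one is non-increasing. At the end of the path the two exponents are equal.
\end{theorem}

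\subsection{Lipschitz perturbations and filtrations}

From now on $M$ is a surface. By Theorem~\ref{t.ps}, a non-empty open set without hyperbolic diffeomorphisms contains a diffeomorphism with a homoclinic tangency, and hence one with a sink or a source~\cite{n}. Passing to inverses if necessary, it is enough to approximate a $C^\infty$ Kupka--Smale diffeomorphism $f$ with a sink. We fix $f$ and a small trapping neighborhood $U_0$ of the orbit of this sink.

Triangulate $M$ and make each triangle equilateral. After a diffeomorphism of $M$, all vertices lie in a small closed disc contained in $f(U_0)$. We use a Riemannian metric equal to this flat metric outside the disc. The flat part has \emph{lattice charts}, whose transition maps lie in $GL(2,\ZZ)\ltimes\ZZ^2$ and have linear parts in a finite group. It also has \emph{standard triangulations} of arbitrarily small mesh.

The distance from a Lipschitz map $g$ to $f$ is $\sup d(f,g)+\operatorname{ess\,sup}\|Dg-Df\|$. When it is small, $g$ is a bi-Lipschitz homeomorphism. Let $\partial g(x)$ be the convex hull of the limits of $Dg(y)$ as $y\to x$. A \emph{convex sequence} over the orbit of $x$ is a choice of $A_k\in\partial g(g^kx)$ for each $k$.

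\begin{definition}
A compact invariant set is \emph{tame} if it is the disjoint union of three compact invariant sets, over which the convex sequences are respectively uniformly contracting, uniformly expanding and dominated.

A \emph{filtration} is a pair of open sets $U^+\supset U_0$ and $U^-$, with $g(\overline{U^+})\subset U^+$ and $g^{-1}(\overline{U^-})\subset U^-$, whose maximal invariant sets are tame. We put $D=M\setminus(U^+\cup U^-)$ and $\Lambda=\Lambda(g)=\bigcap_{k\in\ZZ}g^k(D)$.
\end{definition}

The set $\Lambda$ is contained in the interior of $D$. Replacing $U^\pm$ by iterates makes $D$ an arbitrarily small neighborhood of $\Lambda$.

\begin{lemma}\label{l.smooth}
Let $g$ be at distance less than $\eps$ from $f$ and have a filtration for which $\Lambda$ is tame. Then some hyperbolic diffeomorphism is at distance less than $2\eps$ from $f$.
\end{lemma}

\begin{proof}
Smooth $g$ by convolution in charts and a partition of unity. The result $\tilde g$ is uniformly close to $g$, and $D\tilde g(x)$ is close to the convex hull of the derivatives of $g$ near $x$. Thus $\tilde g$ is a diffeomorphism at distance less than $2\eps$ from $f$.

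By robustness, for every diffeomorphism $C^1$-close to $\tilde g$, the maximal invariant sets in $U^+$, $U^-$ and $D$ are tame. Each chain-transitive set lies in one of them, so there is no homoclinic tangency. Theorem~\ref{t.ps} concludes.
\end{proof}

\subsection{Piecewise affine models}

We call $g$ \emph{piecewise affine} if it is affine on each triangle of a fine triangulation of a neighborhood of $M\setminus U_0$. Approximations by such maps are cut off inside $U_0$. We denote by $S$ the union of the edges.

The \emph{branch} of a triangle is the affine extension of $g$ from that triangle. An \emph{itinerary} of $x$ is a sequence of closed triangles containing the iterates of $x$. The linear parts of their branches form an \emph{admissible sequence}. We use the same terms for piecewise smooth maps.

Fix the prime $p=101$. The \emph{height} of a rational point is the least common denominator of its coordinates in a lattice chart. The point is \emph{integral} if its height is prime to $p$. A piecewise affine map is \emph{arithmetic} if:
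\begin{itemize}
\item[--] for each vertex $v$, the points $pv$ and $g(v)$ are integral;
\item[--] for each triangle, the three residues $pv\bmod p$ are affinely independent and pairwise linearly independent in $\mathbb F_p^2$.
\end{itemize}
These conditions do not depend on the charts.

A map that is affine on a standard triangulation becomes arithmetic after arbitrarily small moves of the vertices and of their images. Indeed, each residue class is dense in $\RR^2$, and when the vertices are treated in turn each residue has to avoid fewer than $20$ lines. The same argument applies to new vertices inserted in the interior of a triangle of an arithmetic map. By planarity, they can be ordered so that each has at most eight earlier neighbors, including the three old vertices.

\begin{definition}\label{d.model}
A \emph{model} is an arithmetic map with a filtration such that the admissible sequences over $\Lambda$ form a hyperbolic family.

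An \emph{unstable arc} is a non-trivial segment $I\subset\Lambda$ such that each $g^{-n}(I)$, $n\geq1$, lies in a single triangle. A \emph{stable arc} is an unstable arc of $g^{-1}$, for the image triangulation.
\end{definition}

An unstable arc is tangent to the unstable direction of an admissible sequence, since its backward iterates are bounded segments.

\begin{lemma}\label{l.arith}
Let $g$ be a model. As long as the orbits stay in $D$:
\begin{enumerate}
\item Integral points have integral images. A rational point of height $H$ has an integral iterate of order at most $\log H$.
\item The line spanned by an edge contains no integral point. Its image by a non-empty composition of branches along an itinerary starting on that edge is not spanned by an edge.
\item No invariant probability measure on $\Lambda$ charges $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By affine independence, a branch has the form $x\mapsto pAx+b$, where $A$ and $b$ have denominators prime to $p$. This gives the first item.

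Linear independence shows that the line of an edge has no integral point. Its images contain one, namely the image of a vertex. This gives the second item.

Consequently, when an orbit meets $S$ for the second time, it lies on two distinct rational lines and is rational. It then becomes integral and never meets $S$ again. Poincar\'e recurrence gives the last item.
\end{proof}

The next lemma, Proposition~\ref{p.arc} and Lemma~\ref{l.gap} use arithmetic only through the third item. They therefore apply to $g^{-1}$ as well.

\begin{lemma}\label{l.growth}
Let $g$ be a model. After shrinking $D$, there are $\lambda>1$ and an open set $\cC$ of tangent lines, which contains all unstable directions over $\Lambda$ and a line at each point of $D$, with the following property.

For every $\beta>0$ there are an arbitrarily large $N$ and $\delta>0$ such that, whenever $x,\dots,g^N(x)\in D$:
\begin{itemize}
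\item[--] the points of $B(x,\delta)$ have at most $e^{\beta N}$ itineraries of length $N$;
\item[--] for some $L_x\geq\lambda^N$, each corresponding product has norm at most $e^{\beta N}L_x$, maps $\overline{\cC}$ into $\cC$, and expands the lines of $\overline{\cC}$ by at least $e^{-\beta N}L_x$.
\end{itemize}
This remains true if small enough translations are inserted between the iterates.
\end{lemma}

\begin{proof}
At a point of $\Lambda$, any past itinerary can be followed by any future one. Hence the compact sets of unstable and of stable directions are disjoint. Let $\cC$ be a neighborhood of the first whose closure avoids the second. It is strictly invariant by a fixed iterate near $\Lambda$, and its lines are expanded comparably to the norm.

By Lemma~\ref{l.arith} and compactness, an orbit segment of length $N$ in $D$ meets $S$ only $o(N)$ times. So a point has $e^{o(N)}$ itineraries, and two of them differ at $o(N)$ times. As the defects are bounded, the norms of their products agree up to a factor $e^{o(N)}$. Finally, for fixed $N$, all itineraries of a small enough ball are itineraries of a single nearby point.
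\end{proof}

The set of points with a given itinerary is convex. Thus the image $g^n(I)$ of a segment is divided into \emph{pieces}, one for each itinerary used. Fix $\beta$ small. If $I$ is tangent to $\cC$, has length at most $\delta$ and its orbit stays in $D$, then $g^N(I)$ has a piece of length at least $2|I|$. In particular:
\begin{equation}\label{e.grow}
\text{every unstable arc has an iterate that contains an unstable arc of length }\delta.
\end{equation}

\section{Hyperbolic piecewise affine approximations}\label{s.A}

In this section we prove Theorem~\ref{t.A}. The idea is to cut the orbits at well-chosen times, and to perturb at these times so that no cancellation occurs there.

Consider the sinks, the sources and the normally hyperbolic irrational periodic circles of $f$. Each is a tame attractor or repeller. Let $X$ be the complement of the union of their basins, taken backward for the repellers. It is compact and invariant, and its ergodic measures have exponents $\chi^-\leq0\leq\chi^+$. Finitely many of these attractors and repellers give a filtration for which $D$ lies in any prescribed neighborhood of $X$.

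\subsection{The gain obtained by cutting orbits}

\begin{lemma}\label{l.conformal}
For any $K>0$, there is a smooth conjugate of $f$, arbitrarily $C^1$-close to $f$, for which every orbit in $X$ has times $a<b$ with $\sigma(a,b)>4K$.
\end{lemma}

\begin{proof}
This is automatic for periodic orbits in $X$, which are saddles. Take $L\gg e^{8K}$, then $\ell\gg Le^{8K}$, and apply Theorem~\ref{t.tower} with $m=3\ell$. Keep the components of $U$ that meet $X$. For $i=0,1,2$ put
\[
\phi_i(x)=\max_{0\leq t\leq\ell}\sigma\big(Df^t(f^{i\ell}x)\big).
\]
Separate $\{\phi_i\leq4K\}$ from $\{\phi_i\geq4K+2\}$ by a smooth curve, so that the three curves have no common point. Cutting off near these curves gives smooth functions $\beta_i\colon U\to[0,1]$, compactly supported in $\{\phi_i<4K+2\}$, such that each $x\in U'$ satisfies one of the following for some $i$:
\begin{itemize}
\item[--] $\beta_i(x)=1$;
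\item[--] $\beta_i=0$ near $x$ and $\phi_i(x)>4K$.
\end{itemize}

Transport $\beta_i$ to $f^{i\ell}(U)$. In Euclidean coordinates on each component, put
\[
H_{s,\varphi}(u,v)=\big(u,\ v+s\rho\,\beta_i(u,v)\sin(u/\rho+\varphi)\big).
\]
Up to $O(\rho)$, its derivative is the shear with coefficient $s\beta_i\cos(u/\rho+\varphi)$. Let $h_0,\dots,h_\ell$ run through these maps with $s$ going from $0$ to $L$ and back, in steps $O(L/\ell)$, first for $\varphi=0$ and then for $\varphi=\pi/2$. Define $h=f^th_tf^{-t}$ on $f^{i\ell+t}(U)$, and $h=\mathrm{id}$ elsewhere.

For small $\rho$, the distance from $hfh^{-1}$ to $f$ is $O(e^{8K}L/\ell)$. Consider $x\in U'$. In the second case above, the derivative along the $i$-th part of the tower is unchanged. In the first case, one of the two extreme shears has coefficient at least $L/2$ in modulus. The corresponding product has $\sigma\geq\log(L/2)-4K-3>4K$.
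\end{proof}

Let $\Psi^m(a,b)$ be the maximum of $\sum_i\sigma(t_i,t_{i+1})$ over the partitions of $[a,b]$ with at most $m$ inner points. Adding a point to a partition never decreases the sum. We write $\Psi^m_n(x)$ and $\sigma_n(x)$ for the values on $[0,n]$ given by $Df$ along the orbit of $x$.

\begin{lemma}\label{l.gain}
Assume the conclusion of Lemma~\ref{l.conformal}. There are $N$ and $n_1$ such that, for all $x\in X$,
\begin{equation}\label{e.gain}
\Psi^2_N(x)>4K,\qquad \sum_{i<n_1}\Psi^4_N(f^ix)>N\,|j(Df^{n_1}(x))|+(K-1)\,n_1 .
\end{equation}
\end{lemma}

\begin{proof}
By compactness of $X$, the first inequality holds for all large $N$. For an invariant measure $\mu$ on $X$, write $j(\mu)=\int j(Df)\,d\mu$. Since $\chi^-\leq0\leq\chi^+$, we have $\int\sigma_n\,d\mu\geq n|j(\mu)|$. We claim that
\[
\liminf_{n\to\infty}\Big(\int\Psi^3_n\,d\mu-n|j(\mu)|\Big)\geq K.
\]
By Fatou's lemma we may assume $\mu$ ergodic.

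If a defect larger than $K$ occurs on $\supp\mu$, it occurs along almost every forward orbit. Then $\Psi^3_n\geq\sigma_n+K$ for large $n$, almost everywhere, and the claim follows.

Otherwise the first inequality in~\eqref{e.gain} gives $\sigma_N>2K$ on $\supp\mu$, and hence $\sigma_{lN}\geq lK$. So the support is dominated. By Theorem~\ref{t.ps} and the definition of $X$, it is hyperbolic of saddle type. The limit is then infinite, which proves the claim.

Thus each $\mu$ has a neighborhood on which $\int\Psi^3_n>n|j|+K-1$ for some $n$. Since $\Psi^4_{n+n'}\geq\Psi^3_n+\sigma_{n'}\circ f^n$, the same inequality holds there for $\Psi^4_N$ and all $N\geq n$. By compactness one $N$ works for all invariant measures. The uniform statement about Birkhoff sums follows.
\end{proof}

\subsection{Markers and jiggling}

\begin{lemma}\label{l.marker}
Let $Y$ be a compact set without periodic points of period at most $N$. Any neighborhood of $Y$ contains a compact set $B$ such that $Y\subset\bigcup_{|t|\leq N}f^t(\Int B)$ and every segment $x,\dots,f^N(x)$ meets $B$ at most three times.
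\end{lemma}

\begin{proof}
Cover $Y$ by compact subsets $Y_1,\dots,Y_q$, each disjoint from its first $N$ iterates. Inductively, let $B_i$ be a thin compact neighborhood, with smooth boundary, of
\[
Y_i'=Y_i\setminus\bigcup_{l<i}\ \bigcup_{|t|\leq N}f^t(\Int B_l).
\]
By Sard's theorem we can require that the curves $f^t(\partial B_l)$, $|t|\leq N$, with distinct indices $l$, are transverse and have no triple point.

A segment through a point of $Y_i'$ meets the earlier $B_l$ only at boundary points. Hence it meets at most two of them. This remains true for segments through $B_i$ if $B_i$ is thin enough. Each $B_l$ is met at most once, so $B=\bigcup B_i$ works.
\end{proof}

In the next lemma, primes refer to an admissible sequence of $g=f\circ\tau$ along an orbit $(x_t)$. Unprimed quantities refer to the sequence $Df(\tau x_t)$.

\begin{lemma}\label{l.jiggle}
For $k\geq1$ and $\eps_1>0$ there is $\Theta>0$, independent of $f$, with the following property. Let $\Gamma$ be a compact subset of an open set $W$ in the flat part, and let $N'\geq1$. For every fine enough standard triangulation there is a homeomorphism $\tau$, affine on its triangles, supported in $W$ and with $\|D\tau-I\|\leq\eps_1$, that satisfies the following.

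Let $[a,b]$ have length at most $6N'$ and contain at most $k$ visits of an orbit of $g$ to $W$. Assume that each endpoint is a visit to $\Gamma$, or is at distance $N'$ from a visit to $\Gamma$ in $[a,b]$. For every partition $(t_i)$ of $[a,b]$ whose inner points are visits to $\Gamma$,
\[
\sigma'(a,b)\geq\max\Big\{\sum_i\sigma'(t_i,t_{i+1}),\ \sum_i\sigma(t_i,t_{i+1})\Big\}-\Theta,\qquad |j'(a,b)-j(a,b)|\leq\Theta .
\]
\end{lemma}

\begin{proof}
The estimate on $j'$ is clear, so we work with norms. Choose open sets $\Gamma\subset W'\Subset W''\Subset W$, and let $\rho$ be the mesh.

Give each vertex a \emph{level} in $\{0,\dots,2k+1\}$ so that adjacent levels differ by at most one. The level is maximal on the triangles that meet $\Gamma$, and zero on those not contained in $W'$. Vertices of level zero are fixed.

Every other vertex $v$ will receive an \emph{index} $e(v)\geq1$. Adjacent vertices get distinct indices, and distinct levels use disjoint sets of indices. In a lattice chart chosen at $v$, we move $v$ by $\rho\,\xi_{e(v)}$, where
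\[
\xi_e=(z_{2e},z_{2e+1}),\qquad z_i=e^{-\theta_i},\qquad\theta_i=\theta\,(100k)^i,
\]
and $\theta$ is large in terms of $k$ and $\eps_1$. On a triangle,
\[
D\tau=I+\sum_vR_v\,\xi_{e(v)}\otimes\ell_v ,
\]
where the sum is over the moved vertices. The chart changes $R_v$ and the differentials $\ell_v$ of the barycentric coordinates belong to fixed finite sets.

The product over $[a,b]$ has the form
\[
P=B_l(I+D_l)B_{l-1}\cdots(I+D_1)B_0,\qquad l\leq k,
\]
where the $B_i$ are products of derivatives of $f$. We view $P$ as a polynomial in the $z_i$ that occur. Let $|P|$ be the largest modulus of a coefficient of one of its entries.

\paragraph{Step 1. Non-degeneracy.}
Suppose that every $D_i$ involves three moved vertices. We claim that $|P|\geq c_k\prod\|B_i\|$ for arbitrary matrices $B_i$. By compactness it suffices to show that the top-degree part $B_lD_l\cdots D_1B_0$ is non-zero when all $B_i\neq0$.

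Substitute $\xi_e=s^ew$, where $s$ is a variable and $w$ is a generic vector. Apply the product to a vector outside $\ker B_0$. We show by induction that after each $B_i$ the resulting polynomial vector $u(s)$ is non-zero, and that either it has constant direction or its leading coefficient is killed by no $\ell_v$.

In both cases the leading coefficient of $D_{i+1}u(s)$ is a non-zero multiple of some $R_vw$, because the three indices are distinct. By genericity $B_{i+1}R_vw\neq0$. If $B_{i+1}$ has rank one, we are in the first case. If it is invertible, genericity puts us in the second. This proves the claim.

In general, the at most $k$ triangles involved miss some positive level. Each triangle has all its levels above that one or all below it, and the triangles at visits to $\Gamma$ are above. The two groups use different variables. Give the variables of the lower group either their actual values or the value zero, and apply the claim to the upper group. By submultiplicativity,
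\begin{equation}\label{e.coef}
\log|P|\geq\max\Big\{\sum_i(\sigma'+j')(t_i,t_{i+1}),\ \sum_i(\sigma+j)(t_i,t_{i+1})\Big\}-C_k .
\end{equation}

\paragraph{Step 2. Choice of the indices.}
Each moved vertex lists the polynomials that can arise along its own $f$-orbit. For this it considers the intervals around time $0$ with at most $k$ visits to $W''$, whose endpoints are such visits or are at distance $N'$ from one of them. It also considers all choices of perturbed times, triangle shapes, charts, fixed vertices and equalities between indices. The length of the list is bounded in terms of $k$.

Declare $e$ \emph{forbidden} if an entry of a listed polynomial has two non-zero coefficients $c,c'$ with
\[
\big|\log|c/c'|\big|\in[\theta_i/4,\,4k\theta_i]\qquad\text{for }i=2e\text{ or }i=2e+1.
\]
These intervals are disjoint, so the number of forbidden indices is bounded in terms of $k$. We can therefore choose indices that are not forbidden, satisfy the rules above, and are bounded in terms of $k$. Let $z_*>0$ be a corresponding lower bound for the $z_i$.

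\paragraph{Step 3. Evaluation.}
As $\rho\to0$, the actual polynomial $P$ is within $o(1)$ of a polynomial listed by each vertex involved. Moreover $|P|$ is bounded below, since $P(0)$ is a product of at most $6N'$ derivatives of $f$.

Take an entry realizing $|P|$, and let $n_0$ bound the number of monomials. At the actual values, its largest term $cz^\alpha$ has modulus at least $|P|z_*^k$. Suppose that another term $c'z^{\alpha'}$ has at least $1/(2n_0)$ times this modulus. Then both coefficients are bounded below, so each vertex sees them up to a factor $2$.

Let $i$ be largest with $\alpha_i\neq\alpha'_i$. Then $\big|\log|c/c'|\big|\in[\theta_i/2,3k\theta_i]$. This makes the corresponding index forbidden for a vertex that uses it, a contradiction. Hence the actual product has norm at least $|P|z_*^k/2$, and~\eqref{e.coef} concludes.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.A}}

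Fix $\eps_1$. Let $\Theta$ be given by Lemma~\ref{l.jiggle} for $k=10^5$, and put $K=10(\Theta+C_0+1)$. Replace $f$ by the conjugate of Lemma~\ref{l.conformal}, and take $N,n_1$ from Lemma~\ref{l.gain}.

Choose a filtration such that~\eqref{e.gain} holds on a neighborhood of $D$, and the first $3N$ iterates of $D$ avoid $\overline{U_0}$. We also require that the finite set $Q$ of periodic points in $D$ of period at most $N$ consists of saddles.

We shall choose a large $N'$, depending on $N$ and $Q$. After that we choose a small union $V$ of open boxes around $Q$, adapted to the hyperbolic splitting, so that $\overline{f^{-1}(V)\cap f(V)}\subset V$. Apply Lemma~\ref{l.marker} to $D\setminus V$, with $B$ disjoint from this last closure.

\paragraph{The cuts.}
Cover $B$ by small compact subsets $B_a$, with multiplicity at most three. For each $a$, consider $t=N$ and the at most six times $t\in[N,3N]$ for which $f^t(B_a)$ comes close to $B$. For each such $t$, choose a partition of $[0,t]$ that realizes $\Psi^{20}_t$ up to an error $1/2$ on $B_a$.

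Let $\Gamma$ be a thin compact neighborhood of the union of the sets $f^u(B_a)$, where $u$ runs over the points of these partitions. Let $W$ be a slightly larger open set. It is disjoint from the maximal invariant sets of $U^\pm$.

Apply Lemma~\ref{l.jiggle} with a very small mesh, and put $g=f\circ\tau$. Orbits of $g$ are then pseudo-orbits of $f$ with arbitrarily small jumps. We show that the admissible sequences over $\Lambda(g)$ are hyperbolic.

\paragraph{Subdivision of an orbit.}
Along an orbit segment in $\Lambda(g)$, select the first visit to $B$, and then repeatedly the first visit that occurs at least $N$ steps later. An interval $[s,s']$ between selected times is \emph{regular} if $s'-s\leq3N$, and is a \emph{gap} otherwise.

In a gap, the orbit lies in $V$ from time $s+2N$ to time $s'-N-1$. So it comes close to $B$ only within $2N+1$ steps of the ends, and visits $W$ only within $5N+2$ steps of the ends. Since $Q$ is hyperbolic, there are constants $c_Q,C_Q$, independent of $N'$ and $V$, such that inside any gap
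\begin{equation}\label{e.gap}
\sigma'(a,b)\geq|j'(a,b)|+c_Q(b-a)-C_Q,\qquad\text{and all defects are at most }C_Q.
\end{equation}

Subdivide each gap longer than $3N'$ into intervals with lengths in $[N',2N']$, the first and the last having length $N'$. The initial and final parts of the orbit segment are treated in the same way if they are longer than $3N'$. Otherwise they are discarded, at a bounded cost. Let $(s_i)$ be the resulting sequence of times.

At most $60$ passages close to $B$ can produce visits to $W$ in two consecutive intervals. Each produces at most $3\cdot7\cdot22$ visits. So Lemma~\ref{l.jiggle} applies with $k=10^5$, and gives:
\begin{itemize}
\item[--] the defect at a selected visit to $B$ is at most $\Theta$;
\item[--] on a regular interval, $\sigma'\geq\Psi^{20}-\Theta-1$;
\item[--] on a regular interval or an undivided gap, $\sigma'\geq4K-\Theta-1$.
\end{itemize}
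Together with~\eqref{e.gap}, this verifies the hypotheses of Lemma~\ref{l.chain} if $N'$ is large.

\paragraph{The estimate.}
Consider a maximal run of regular intervals, of total length $\ell$. Cut it along a grid of spacing $N$, and give each block its optimal partition for $\Psi^4$. Each regular interval contains at most $20$ of these cuts. Averaging over the $N$ grids and using~\eqref{e.gain}, we get
\[
\sum_i\Psi^{20}(s_i,s_{i+1})\geq|j|+(K-2)\ell/N-C,
\]
where $j$ is taken over the run. The run has at most $\ell/N$ intervals. By the choice of $K$, it contributes at least $|j'|+\ell/N-C$ to the sum in Lemma~\ref{l.chain}.

By~\eqref{e.gap}, a gap of length $\ell$ contributes at least $|j'|+c_Q\ell/2-C$ if $N'$ is large. None of these constants depends on $V$.

Finally, a gap starting at $s$ forces an entry into $V$ during $[s,s+2N]$. Indeed $x_{s+2N}\in V$, whereas $x_{s-1}$ and $x_{s+1}$ are not both in $V$. The time between two entries tends to infinity as $V$ shrinks. For small $V$ the constants lost at the gaps are therefore absorbed, and
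\[
\sigma'(a,b)\geq|j'(a,b)|+c(b-a)-C
\]
along every orbit in $\Lambda(g)$.

Now interpolate $g$ affinely on a much finer standard triangulation, and move the vertices to make the map arithmetic. By robustness the result is a model. Its distance to the original $f$ is $O(\eps_1)$. \qed

\section{Removing the stable and unstable arcs}\label{s.B}

In this section we prove Theorem~\ref{t.B}. Fix a small $\eps>0$ and a bound $L$ for the derivatives of the maps near $f$ and of their inverses. Let $T,\pi_0$ be given by Theorem~\ref{t.bb} for $\eps/4$.

Choose $\eps_1<\eps/4$ so small that the sequences $2\eps_1$-close to $T$-dominated sequences bounded by $L$ form a dominated family. Let $g$ be a model that is $\eps_1$-close to $f$.

Periodic orbits in $\Lambda$ avoid $S$, so $g$ is affine near them. Put $\eps_0=\eps/(20L)$. A periodic orbit in $\Lambda$, of period $\pi\geq\pi_0$, is \emph{weak} if it is not $T$-dominated and $j(Dg^\pi)\leq\eps_0\pi$.

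A curve \emph{crosses} a periodic orbit if one of its iterates contains a path, in a small linearizing box, that joins the two sides of the local stable segment. This property is $C^0$-open.

\subsection{Where the unstable arcs go}

\begin{proposition}\label{p.arc}
Every unstable arc $I$ satisfies one of the following properties.
\begin{itemize}
\item[--] It crosses weak periodic orbits of arbitrarily large period.
\item[--] It meets the basin of a tame attractor $A\subset\Lambda$ whose periodic orbits are $T$-dominated.
\end{itemize}
\end{proposition}

\begin{proof}
We first construct a measure and estimate its entropy.

\paragraph{Step 1. A measure carried by arcs.}
For a piece $J$ of $g^n(I)$, let $\lambda_J$ be the factor by which it has been expanded. Put $Z_n=\sum_J\lambda_J^{-1}$. Divide each $J$ into at most $1+|J|/\delta$ parts of length at most $\delta$. Since $\sum|J|/\lambda_J=|I|$, Lemma~\ref{l.growth} gives
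\[
Z_{n+N}\leq\tfrac12\big(Z_n+|I|/\delta\big).
\]
So $Z_n$ is bounded. For the normalized length $m_I$ on $I$, the pieces shorter than $\eta$ thus have $g^n_*m_I$-mass $O(\eta)$.

Let $\nu$ be a limit of $\frac1n\sum_{k<n}g^k_*m_I$. It follows that $\nu$ is an average of normalized length measures on unstable arcs that are limits of pieces. Hence $\nu$-almost every point is interior to such a \emph{limit arc}, contained in $\supp\nu$.

Let $\cP$ be the partition into triangles. Its boundary is null for every invariant measure. An atom of $\bigvee_{k<n}g^{-k}\cP$ meets $I$ in a segment of length at most $C/\lambda_J$. Also, $\log\lambda_J$ is a Birkhoff sum of the logarithmic expansion along $E^u$, which is continuous at points whose orbit avoids $S$. Misiurewicz's argument for the variational principle~\cite[Theorem 8.6]{w} therefore gives
\begin{equation}\label{e.entropy}
h_\nu(\cP)\geq\int\chi^+\,d\nu .
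\end{equation}

\paragraph{Step 2. Rhombi.}
Let $\mu$ be a typical ergodic component of $\nu$, and assume $h=h_\mu(\cP)>0$. Its conditional measures on the atoms of $\bigvee_{k\geq0}g^{-k}\cP$ then have no point masses. These atoms are convex and lie in stable lines. So almost every point is interior to a stable segment whose points share its forward itinerary.

Choose $\eta>0$ and a set $G$ of positive measure with the following properties.
\begin{itemize}
\item[--] Each $x\in G$ is the midpoint of such a stable segment and of a limit arc, both of length $2\eta$.
\item[--] The diameter of $G$ is much smaller than $\eta$, and $E^s,E^u$ are almost constant on $G$.
\item[--] The limits giving the Lyapunov exponents and the Shannon--McMillan--Breiman theorem are uniform on $G$.
\end{itemize}
For infinitely many $n$ we have $\mu(G\cap g^{-n}G)\geq\mu(G)^2/2$. This set then meets at least $e^{nh-o(n)}$ cylinders of length $n$.

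Let $x$ be in this set. Its cylinder is convex. So it contains the rhombus whose diagonals are the stable segment at $x$ and the preimage by $g^n$ of the limit arc at $g^n(x)$. This rhombus has area $e^{-n\chi^++o(n)}$, and its image has area $e^{n\chi^-+o(n)}$. Distinct cylinders have disjoint interiors, and so do their images. Thus
\[
h\leq\chi^+\qquad\text{and}\qquad h\leq-\chi^- .
\]
With~\eqref{e.entropy}, almost every ergodic component satisfies $h=\chi^+>0$, and hence $\chi^++\chi^-\leq0$.

\paragraph{Step 3. The non-dominated case.}
Suppose that $E^s\oplus E^u$ violates the inequality of $T$-domination on a set of positive measure, and take such a component $\mu$. By the ergodic theorem we may assume that, for $x\in G$ and $n$ large, it is violated with a definite margin at a time in $[n/3,2n/3]$.

Use coordinates $(u,s)$ along $E^u(x),E^s(x)$, centered at $x$. The rhombus is $\{|\lambda_nu|+|s|\leq\eta\}$, where $\lambda_n$ is the unstable multiplier. On it, $g^n$ has the form
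\[
(u,s)\mapsto w+R(\lambda_nu,\lambda_n's),
\]
with $|w|\ll\eta$, $R$ close to the identity, and $\lambda_n'$ small. It has a fixed point $q$ with $|\lambda_nu|+|s|\ll\eta$. Its contracting eigenline satisfies $|\lambda_n\,du|\ll|ds|$. So the rhombus contains a stable segment of length $\eta$ centered at $q$.

This segment cuts the limit arc at $x$ transversally. Hence it cuts pieces of iterates of $I$, and $I$ crosses the orbit of $q$. This orbit has the same $n$ matrices as $x$. It is therefore not $T$-dominated, and $j(Dg^n(q))\leq o(n)$. As exponentially many cylinders are available, its period can be taken arbitrarily large. The first alternative holds.

\paragraph{Step 4. The dominated case.}
Otherwise, by passing to limits, every orbit in $A=\supp\nu$ has a $T$-dominated admissible sequence. By the choice of $\eps_1$, the convex sequences over $A$ are dominated. An invariant measure on the compact space of these sequences does not charge $S$, so it has the exponents of admissible sequences. The convex sequences over $A$ are therefore hyperbolic.

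Consequently there are stable and unstable cone fields near $A$ that are invariant by a fixed iterate, for all convex sequences. The image of a short chord is given by a matrix in the convex hull of the nearby derivatives. So iterates of unstable arcs in $A$ are never folded: they are locally graphs tangent to the unstable cone, and their short chords are expanded.

By Step 1 and recurrence, almost every point is the center of such a graph, of uniform size and contained in $A$. By density and compactness this holds for every point of $A$.

Fix a large $n$. Let $y$ be very close to $A$, let $x\in A$ be a nearest point, and let $\gamma$ be the graph through $x$. Choose $x'\in\gamma$ such that the short chord from $g^n(y)$ to $g^n(x')$ lies in the stable cone. Then the chord from $y$ to $x'$ lies in the stable cone too, so $d(y,x')\leq Cd(y,x)$. Hence
\[
d(g^ny,A)\leq C\lambda^{-n}d(y,A)
\]
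for some $\lambda>1$. Thus $A$ is a tame attractor. The iterates of $I$ accumulate on it, so $I$ meets its basin.
\end{proof}

\subsection{Turning a weak orbit into a sink}

\begin{lemma}\label{l.da}
Let $(A_k)$ be the derivatives along a weak periodic orbit. There is a periodic sequence of piecewise affine homeomorphisms $F_k$ of the plane, equal to $A_k$ outside a compact set and with $\|DF_k-A_k\|<\eps/2$, such that:
\begin{enumerate}
\item there is a sink whose basin contains the stable line of $(A_k)$;
\item along the orbit segments that avoid a small trapping neighborhood of this sink, the admissible sequences form a hyperbolic family;
\item $N$ iterates divide any segment into at most $CN^C$ affine parts.
\end{enumerate}
These properties persist, with uniform constants, under small moves of the vertices and of their images that keep $F_k=A_k$ outside the compact set.
\end{lemma}

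\begin{proof}
Multiply the matrices by a scalar going from $1$ to $e^{-2\eps_0}$, so that the sum of the exponents becomes negative. Then follow the path of Theorem~\ref{t.bb}, multiplied by the same scalar. Stop shortly after the larger exponent becomes negative. The two exponents remain distinct, and the smaller one remains negative.

After a small smoothing, this path can be written
\[
A_{k,s}=C_{k+1,s}\,\diag(a_s,b_s)\,C_{k,s}^{-1},\qquad s\in[0,1].
\]
Here $0<b_s<\min(a_s,1)$, $da_s/ds<0$ and $a_1<1<a_0$. The matrices $C_{k,s}$ are periodic in $k$ up to the signs of their columns.

Let $s(r)$ be a smooth function equal to $1$ near $0$ and to $0$ near infinity. We take $s'<0$ where $0<s<1$, and $|rs'(r)|$ very small. For $z=(x,y)$ put
\[
\Phi(z)=(a_{s(|z|)}x,\ b_{s(|z|)}y),\qquad H_k(z)=C_{k,s(|z|)}z,\qquad F_k=H_{k+1}\circ\Phi\circ H_k^{-1}.
\]
By slow variation these are diffeomorphisms. The derivative $D\Phi$ is close to $\diag(a_s,b_s)$, and $DF_k$ is close to $A_{k,s}$. In particular the derivatives are dominated, and the weaker direction is uniformly contracted.

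The map $\Phi$ contracts $y$ uniformly and preserves both axes. On the $x$-axis it has a sink at $0$ and two hyperbolic saddles $(\pm r_0,0)$, where $a_{s(r_0)}=1$. Points beyond the saddles tend to infinity, and the $y$-axis lies in the basin of the sink. It follows that every orbit spends a bounded number of steps outside the union of the outer linear region and of given neighborhoods of these three points.

Now interpolate $F_k$ on a fine triangulation, with the three periodic orbits in the interiors of triangles. The preceding description persists. The first item holds because the stable line is invariant in the outer region and enters a compact subset of the basin.

An orbit consists of boundedly many exceptional steps and boundedly many stretches along which the dynamics is linear and periodic. Away from the sink these stretches are hyperbolic, so domination gives the second item. Counting the outer region as one cell, there are polynomially many itineraries of length $N$. Each cut point of a segment is determined by an itinerary, a time and an edge. This gives the third item.
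\end{proof}

\subsection{End of the proof of Theorem~\ref{t.B}}

The unstable arcs of length $\delta$ form a compact set, and both alternatives of Proposition~\ref{p.arc} are open. By~\eqref{e.grow}, there are finitely many weak orbits and tame attractors such that every unstable arc crosses one of the orbits or meets one of the basins. Do the same for $g^{-1}$, using periodic orbits of larger periods.

Add small trapping neighborhoods of the chosen attractors to $U^+$, and of the chosen repellers to $U^-$. They avoid the chosen periodic orbits, which are not $T$-dominated.

Near each chosen periodic orbit, replace $g$ by the maps of Lemma~\ref{l.da}, rescaled by a small factor $t$. For the orbits chosen for $g^{-1}$, use the inverse construction. Complete the triangulation inside the old triangles, and move the new vertices and their images by $o(t)$ to obtain an arithmetic map $g_t$. It equals $g$ outside zones of size $O(t)$, and is at distance less than $\eps$ from $f$. Add the rescaled trapping neighborhoods of the new sinks and sources to the filtration.

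Fix a length $N$. For small $t$, an orbit segment of length $N$ in $\Lambda(g_t)$ either avoids the zones, or stays close to one of the chosen periodic orbits throughout. In the second case it is an orbit segment of a rescaled local construction. By robustness, $g_t$ is a model, with hyperbolicity constants independent of $t$.

The same alternative bounds the number of affine parts of a short segment in $\Lambda(g_t)$. We cut only along the old edges and the edges in the zones, since the other new edges carry no corner. By Lemmas~\ref{l.growth} and~\ref{l.da}, the number of parts after $N$ steps is at most $\max(e^{\beta N},CN^C)$. For small $\beta$ and large $N$, this is less than half the expansion along unstable directions.

So there is $\delta'>0$, independent of $t$, with the following property. If $g_t$ has an unstable arc, then $\Lambda(g_t)$ contains a segment $I_t$ of length $\delta'$ whose backward iterates are segments, each contained in an old triangle.

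Suppose that this happens for a sequence $t\to0$. A limit of the $I_t$ is an unstable arc of $g$. It either enters one of the added trapping regions or crosses a chosen weak orbit. For small $t$, an iterate of $I_t$ then enters the same region or meets the local stable segment of that orbit. This segment lies in the basin of the new sink. Both cases contradict $I_t\subset\Lambda(g_t)$.

Stable arcs are excluded in the same way. \qed

\section{Removing the corners}\label{s.C}

In this section we prove Theorem~\ref{t.C}. Let $g$ be a model without stable or unstable arcs. We shrink $D$ so that Lemma~\ref{l.growth} holds for $g$ and $g^{-1}$. Let $L>2$ be a Lipschitz constant for all the maps below and their inverses.

Bi-infinite pseudo-orbits in $D$ with small jumps stay near $\Lambda$. They are therefore at a definite distance from $U^\pm$.

\subsection{Gaps at all scales}

\begin{lemma}\label{l.gap}
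There is $\lambda_0>1$ such that, for every $\alpha\in(0,1)$ and every small enough $s>0$, the following holds. Let $\tau$ be a diffeomorphism that is $s^\alpha$-close to the identity in the $C^1$ distance, and put $g_1=g\circ\tau$. Every ball of radius $s$ centered in $D$ contains a point $y$ such that every sequence with
\[
d(y_0,y)\leq s^{1+\alpha},\qquad d(y_{k+1},g_1(y_k))\leq s^{1+\alpha}\lambda_0^k
\]
enters $U^+$. The same holds for $g_1^{-1}$ and $U^-$.
\end{lemma}

We call $y$ an \emph{escape point}, or a \emph{backward escape point}, at scale $s$.

\begin{proof}
Take $1<\lambda_0<\lambda$, and apply Lemma~\ref{l.growth} with $\beta$ small in terms of $\alpha$. Let $C_N$ and $1/\zeta$ be large constants depending on $N$. Call $y$ \emph{$\eta$-escaping} if the conclusion holds with initial error $\eta$ and jumps $\zeta\eta\lambda_0^k$.

First consider a segment tangent to $\overline\cC$, of fixed length, with midpoint in $D$. Some point of it enters $U^+$ under $g$. Otherwise Lemma~\ref{l.growth} would give pieces of length bounded below in arbitrarily late iterates, and a limit of these pieces would be an unstable arc. By compactness, each such segment contains a $c$-escaping point, for a uniform $c>0$ and all $\tau$ close to the identity.

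Now let $J$ be a shorter segment tangent to $\cC$, with midpoint $x\notin U^-$. If $x$ enters $U^+$ within $N$ steps, it is $c$-escaping. Otherwise, in the composition $g_1^N$, replace each $\tau$ by the translation that agrees with it at the corresponding iterate of $x$. Call the resulting map $G$. At distance $O(|J|)$ from $x$, it differs from $g_1^N$ by at most $C_Ns^\alpha|J|$.

By Lemma~\ref{l.growth}, $G$ is $e^{\beta N}L_x$-Lipschitz near $x$. Moreover $G(J)$ contains a segment $J'$ tangent to $\cC$ with
\[
|J'|=e^{-2\beta N}L_x|J|.
\]
Suppose that $y'\in J'$ is $\kappa'|J'|$-escaping, with $\kappa'\leq1$. Put $\kappa=e^{-4\beta N}\kappa'$, and assume $\kappa\geq C_Ns^\alpha$. We claim that $G^{-1}(y')$ is $\kappa|J|$-escaping. Indeed, after $N$ steps the error is at most
\[
e^{\beta N}L_x\,\kappa|J|+C_N(\zeta\kappa+s^\alpha)|J|\leq\kappa'|J'|.
\]
The later jumps are allowed because $\kappa'|J'|\geq\lambda_0^N\kappa|J|$.

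Start with a segment of length $s$ through the center of the ball. One of the two terminal cases is reached after at most
\[
1+\frac{\log(1/s)}{N(\log\lambda-2\beta)}
\]
steps. Going back through these steps, all the values of $\kappa$ exceed $s^{\alpha/2}$ if $\beta$ and then $s$ are small. This justifies the assumption on $\kappa$ and proves the lemma.
\end{proof}

\subsection{Separating the visits to the edges}

\begin{proposition}\label{p.sep}
There is $C_1>0$ such that, for large $n$ and $r_1=e^{-C_1n}$, there is a diffeomorphism $\tau_1$ with the following properties. It is the identity near $S$ and is $O(r_1^{1/2})$-close to the identity in the $C^1$ distance. For $g_1=g\circ\tau_1$ and $\rho=r_1^{7/4}$, a bi-infinite $\rho$-pseudo-orbit of $g_1$ in $D$:
\begin{itemize}
\item[--] is never $\rho$-close to a vertex;
\item[--] is never $\rho$-close to $S$ at two distinct times that differ by at most $n$.
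\end{itemize}
\end{proposition}

\begin{proof}
A branch multiplies heights by a bounded factor. Distinct rational points of heights $H,H'$ are at distance at least $c/(HH')$. An integral point of height $H$ is at distance at least $c/H$ from $S$.

Suppose that a $\rho$-pseudo-orbit of $g$ is $\rho$-close to $S$ at times $0$ and $k$, with $1\leq k\leq n$. At time $k$ it is within $\rho e^{Cn}$ of the line of an edge and of the image of such a line by $k$ branches. By Lemma~\ref{l.arith} these two lines are distinct. Their equations have integer coefficients bounded by $e^{Cn}$. For large $C_1$ they cannot be parallel, and the pseudo-orbit is within $\rho e^{Cn}$ of their intersection, for a larger $C$. This intersection is a non-integral point of height at most $e^{Cn}$.

Let $R$ be the set of non-integral points of $D$ with this bound on the height. It contains the vertices that lie in $D$. For each $v\in R$ whose orbit stays in $D$ until it becomes integral, let $v^*$ be its first integral iterate. Let $R^*$ be the set of these points. They are reached in $O(n)$ steps and have heights $e^{O(n)}$.

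No forward iterate of a point of $R^*$ belongs to $R^*$. Indeed such an iterate has an integral preimage, whereas the points of $R^*$ do not. Choose $c_1>0$ small and then $C_1$ large, and put $k_1=c_1\log(1/r_1)$. The height estimates give $L^{k_1}\leq r_1^{-1/10}$ and the following properties, as long as the orbits stay in $D$.
\begin{itemize}
\item[(a)] The set $R^*$ is $r_1^{1/4}$-separated. Its iterates of orders $0,\dots,n$ are at distance at least $r_1^{1/4}$ from $S$.
\item[(b)] The non-integral forward iterates of the points of $R$, and the iterates of orders $1\leq k\leq k_1$ of the points of $R^*$, are at distance at least $r_1^{1/4}$ from $R^*$.
\end{itemize}

Fix $\alpha<\min(\frac12,c_1\log\lambda_0)$. For each $v^*\in R^*$, choose an escape point $y$ of $g$ at scale $r_1$ in $B(v^*,r_1)$. Let $\tau_1$ be the translation by $y-v^*$ on this ball, cut off inside $B(v^*,r_1^{1/2})$.

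Suppose that a pseudo-orbit $(x_k)$ of $g_1$ contradicts the statement. By (a), it avoids the support of $\tau_1$ during the $n$ steps before any passage close to $S$. Hence, in either case, it passes within $\rho e^{Cn}$ of a point $v\in R$.

By (b), it then follows the orbit of $v$ without meeting the support. That orbit cannot leave $D$, so the pseudo-orbit arrives within $r_1^{3/2}$ of $v^*$, say at time $0$.

The sequence $y_k=\tau_1(x_k)$ starts within $r_1^{1+\alpha}$ of $y$. Up to time $k_1$ it stays within $r_1^{4/5}$ of the orbit of $v^*$. By (b) it avoids the support during this time, so its jumps for $g$ are at most $\rho$. Its later jumps are $O(r_1)$, which is less than $r_1^{1+\alpha}\lambda_0^k$ for $k\geq k_1-1$. By Lemma~\ref{l.gap} it enters $U^+$, a contradiction.
\end{proof}

\subsection{Squeezing the edges: end of the proof of Theorem~\ref{t.C}}

Fix $\eps_2>0$, so small that a Lipschitz perturbation of size $O(\eps_2)$ keeps the distance to $f$ below $\eps$ and is covered by robustness. Let $g_1,r_1,\rho$ be as in Proposition~\ref{p.sep}, and put
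\[
r=r_1^2,\qquad\rho'=r_1^{15/8},\qquad m=\lfloor\gamma n\rfloor .
\]
Choose $\gamma\in(0,1/10)$ and then $\alpha\in(0,1/10)$, independently of $n$, so that for large $n$
\begin{equation}\label{e.const}
L^{10m}\leq\min\big(r_1^{-1/8},\lambda_0^{n/2}\big),\qquad(1+\eps_2)^{-m}\leq r^{5\alpha}.
\end{equation}
Lemma~\ref{l.gap} applies to $g_1$ at all scales in $[r^2,r^{1/2}]$.

Divide each edge into intervals with lengths in $[r,2r]$. Call an interval \emph{active} if it meets a bi-infinite $\rho'$-pseudo-orbit of $g_1$ in $D$.

For $I$ active and $k\in\{-1,1,2,\dots,m+1\}$, consider the neighborhood of radius $2rL^{m+1}$ of $g_1^k(I)$. By Proposition~\ref{p.sep} and~\eqref{e.const}, it avoids $S$. Two such neighborhoods are disjoint unless they have the same $k$ and come from the same edge. Indeed, pulling back an intersection would give a pseudo-orbit that is $\rho$-close to a vertex, or to $S$ at two nearby times.

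Let $c\colon[0,1]\to I$ be an affine parametrization and put $c_k=g_1^k\circ c$. For $1\leq k\leq m+1$, the curve $c_k$ is $C^1$. Its derivative is constant up to a relative error $O(r_1^{1/2}L^{2m})=o(1)$, also over the neighboring intervals. We define a homeomorphism $\tau_2$ by three kinds of perturbations, for all active intervals at once.

\paragraph{The endpoints, at time $-1$.}
The preimages $g_1^{-1}(e)$ of the endpoints $e$ of active intervals are $r/L$-separated. Near each of them, let $\tau_2^{-1}$ be the translation that sends it to a backward escape point at scale $\eps_2r/(100L)$. We cut off in the ball of radius $r/(4L)$.

\paragraph{The squeezing, at times $1,\dots,m$.}
On the diamond $\{|u|\leq\min(t,1-t)\}$, put $H(t,u)=(t+\eps_2\xi(t,u),u)$. Here $\xi$ is a fixed Lipschitz function that vanishes on the boundary and satisfies
\[
\xi(t,0)=t\ \text{ on }[0,\tfrac14],\qquad\xi(t,0)=\tfrac12-t\ \text{ on }[\tfrac14,\tfrac34],\qquad\xi(t,0)=t-1\ \text{ on }[\tfrac34,1].
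\]
Let $h$ be the restriction of $H$ to $u=0$. By~\eqref{e.const},
\begin{equation}\label{e.squeeze}
|h^m(t)-\tfrac12|\leq r^{-2\alpha}(1+\eps_2)^{-m}\leq r^{3\alpha}\qquad\text{for }t\in[r^{2\alpha},1-r^{2\alpha}].
\end{equation}
Put $\Xi_k(t,u)=c_k(t)+u\nu_k$, where $\nu_k$ is the vector $c_k'(\frac12)$ turned by a right angle. This map is almost a similarity. On the image of the diamond, let $\tau_2=\Xi_k\circ H\circ\Xi_k^{-1}$. The diamonds over adjacent intervals meet only at their common endpoint.

\paragraph{The center, at time $m+1$.}
Let $\ell_I$ be the length of $c_{m+1}$. Near $c_{m+1}(\frac12)$, let $\tau_2$ be the translation that sends this point to an escape point at scale $\eps_2\ell_I/100$. We cut off in the ball of radius $\ell_I/4$.

\medskip
These supports have disjoint interiors and avoid $S$. The map $\tau_2$ is $O(\eps_2)$-close to the identity in the Lipschitz distance, and moves points by at most $2rL^{m+1}$. Put $g_2=\tau_2\circ g_1$.

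\begin{lemma}\label{l.final}
For large $n$, the set $\Lambda(g_2)$ is disjoint from $S$.
\end{lemma}

\begin{proof}
Suppose that $x\in\Lambda(g_2)\cap S$. Its orbit is a $\rho'$-pseudo-orbit of $g_1$, so $x=c(t)$ lies in an active interval $I$.

A visit to one of the supports attached to time $k$ forces the orbit to be $\rho$-close to $S$ exactly $k$ steps earlier. By Proposition~\ref{p.sep}, apart from the times $-1,1,\dots,m+1$, the orbit therefore avoids the support of $\tau_2$ at all times of modulus less than $n-m-1$.

Each scale $s$ used above satisfies $s\geq c\,rL^{-m-1}$ and $s^\alpha\geq r^{2\alpha}$. By~\eqref{e.const},
\[
2rL^{m+1}\leq s^{1+\alpha}\lambda_0^{n/2}.
\]
So all the other displacements by $\tau_2$ along this orbit are among the jumps allowed in Lemma~\ref{l.gap}.

Assume first that $t$ is within $r^{2\alpha}$ of $0$ or $1$. Then $\tau_2^{-1}(g_2^{-1}x)$ is within $2Lr^{1+2\alpha}$ of a backward escape point. This is less than $s^{1+\alpha}$ for the corresponding scale $s$. Hence the sequence $\tau_2^{-1}(g_2^{-k-1}x)$ enters $U^-$, which is impossible.

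Otherwise, $g_2^k(x)=c_k(h^k(t))$ for $1\leq k\leq m$. By~\eqref{e.squeeze}, the point $g_2^{m+1}(x)$ is within $2\ell_Ir^{3\alpha}$ of an escape point. This is again less than $s^{1+\alpha}$. Hence the forward orbit of $x$ enters $U^+$, which is also impossible.
\end{proof}

At a point $x\notin S$, the whole set $\partial g_2(x)$ is $O(\eps_2)$-close to $Dg(x)$. As $n\to\infty$, the map $g_2$ converges uniformly to $g$. By Lemma~\ref{l.final} and robustness, the convex sequences over $\Lambda(g_2)$ are hyperbolic, and the maximal invariant sets in $U^\pm$ remain tame.

Lemma~\ref{l.smooth} now gives a hyperbolic diffeomorphism at distance less than $2\eps$ from $f$. This proves Theorem~\ref{t.C}, and with it the Main Theorem. \qed

\begin{thebibliography}{CCGWY}\small
\bibitem[ABCD]{abcd} F. Abdenur, C. Bonatti, S. Crovisier, L. J. D\'\i az, Generic diffeomorphisms on compact surfaces. \emph{Fund. Math.} 187 (2005).
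\bibitem[AS]{as} R. Abraham, S. Smale, Nongenericity of $\Omega$-stability. \emph{Proc. Sympos. Pure Math.} 14 (1970).
\bibitem[BB]{bb} J. Bochi, C. Bonatti, Perturbation of the Lyapunov spectra of periodic orbits. \emph{Proc. London Math. Soc.} 105 (2012).
\bibitem[BBD]{bbd} J. Bochi, C. Bonatti, L. J. D\'\i az, Robust criterion for the existence of nonhyperbolic ergodic measures. \emph{Comm. Math. Phys.} 344 (2016).
\bibitem[BG]{bg} J. Bochi, N. Gourmelon, Some characterizations of domination. \emph{Math. Z.} 263 (2009).
\bibitem[BC]{bc} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e. \emph{Invent. Math.} 158 (2004).
\bibitem[BCW]{bcw} C. Bonatti, S. Crovisier, A. Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer. \emph{Publ. Math. IH\'ES} 109 (2009).
\bibitem[CCGWY]{ccgwy} C. Cheng, S. Crovisier, S. Gan, X. Wang, D. Yang, Hyperbolicity versus non-hyperbolic ergodic measures inside homoclinic classes. \emph{Ergodic Theory Dynam. Systems} 39 (2019); arXiv:1507.08253.
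\bibitem[Ch]{ch} N. Chernov, Statistical properties of piecewise smooth hyperbolic systems in high dimensions. \emph{Discrete Contin. Dynam. Systems} 5 (1999).
\bibitem[Co]{cong} N. D. Cong, A generic bounded linear cocycle has simple Lyapunov spectrum. \emph{Ergodic Theory Dynam. Systems} 25 (2005).
\bibitem[Cr]{cr} S. Crovisier, Perturbation de la dynamique de diff\'eomorphismes en topologie $C^1$. \emph{Ast\'erisque} 354 (2013); numbering of arXiv:0912.2896.
\bibitem[CP]{cp} S. Crovisier, E. Pujals, Critical set for surface diffeomorphisms revisited. arXiv:2601.08208.
\bibitem[DG]{dg} L. J. D\'\i az, A. Gorodetski, Non-hyperbolic ergodic measures for non-hyperbolic homoclinic classes. \emph{Ergodic Theory Dynam. Systems} 29 (2009).
\bibitem[DYZ]{dyz} L. J. D\'\i az, J. Yang, J. Zhang, A conservative partially hyperbolic dichotomy: hyperbolicity versus nonhyperbolic measures. arXiv:2502.12505.
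\bibitem[K]{k} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem[MMP]{mmp} C. Matheus, C. G. Moreira, E. Pujals, Axiom A versus Newhouse phenomena for Benedicks--Carleson toy models. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
\bibitem[Mi]{mi} V. M. Millionshchikov, Systems with integral separation are everywhere dense in the set of all linear systems of differential equations. \emph{Differ. Uravn.} 5 (1969).
\bibitem[Mo]{mo} C. G. Moreira, There are no $C^1$-stable intersections of regular Cantor sets. \emph{Acta Math.} 206 (2011).
\bibitem[N]{n} S. Newhouse, Diffeomorphisms with infinitely many sinks. \emph{Topology} 13 (1974).
\bibitem[PS]{ps} E. Pujals, M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms. \emph{Ann. of Math.} 151 (2000).
\bibitem[Sz]{sz} G. Szab\'o, The Rokhlin dimension of topological $\ZZ^m$-actions. \emph{Proc. London Math. Soc.} 110 (2015).
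\bibitem[T]{th} W. Thurston, The theory of foliations of codimension greater than one. \emph{Comment. Math. Helv.} 49 (1974).
\bibitem[W]{w} P. Walters, \emph{An introduction to ergodic theory}. Springer, 1982.
\bibitem[WZ]{wz} X. Wang, J. Zhang, Ergodic measures with multi-zero Lyapunov exponents inside homoclinic classes. arXiv:1604.03342.
\bibitem[Y]{y} L.-S. Young, Bowen--Ruelle measures for certain piecewise hyperbolic maps. \emph{Trans. Amer. Math. Soc.} 287 (1985).
\end{thebibliography}

\end{document}
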